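# Smooth response through a sign change of the central exponent for partially hyperbolic diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tsujii and Zhang constructed, for each $r$, a connected open set of non-invertible partially hyperbolic maps of $\mathbb T^2$ on which the SRB measure varies in a $C^r$ way while its central Lyapunov exponent changes sign. The degree of their maps must be large in terms of $r$. We prove that the same phenomenon occurs for diffeomorphisms of $\mathbb T^3$, and that their theorem holds in degree $2$ for every $r$. In both cases the central exponent is itself $C^r$.

## 1. Results

Let $\mathbb T=\mathbb R/\mathbb Z$. As in [TZ1], an *SRB measure* $\mu_f$ is an invariant probability for which Lebesgue almost every point is generic. Its central exponent is denoted $\chi^c(f)$. An open set of maps has *$C^r$ response* if $t\mapsto\int\varphi\,d\mu_{f_t}$ is $C^r$ for every smooth family $f_t$ in the set and every smooth $\varphi$.

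### Previous results

- Ruelle [R] proved differentiability of the SRB measure for Axiom A attractors. Dolgopyat [D2] proved differentiability *at* certain maps with isometric centre, but not on a neighbourhood of them.
- Zhang [Z] proved $C^r$ response near stably ergodic endomorphisms $(x,y)\mapsto(\lambda x,y+\tau(x))$. He also found a mostly contracting diffeomorphism of $\mathbb T^3$ at which differentiability fails.
- Tsujii and Zhang [TZ1] obtained a spectral gap, $C^r$ densities, $C^r$ response and a sign change of $\chi^c$ on a path-connected open set of endomorphisms of $\mathbb T^2$. The degree is large depending on $r$. Smoothness of $\chi^c$ is observed there only numerically.
- For diffeomorphisms, the preprint [TZ2] proves exponential convergence to a unique SRB measure near time-one maps of generic volume-preserving three-dimensional Anosov flows. Its main theorems do not address response.

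To my knowledge, no open set of diffeomorphisms was known on which the SRB measure is even once differentiable while $\chi^c$ changes sign. The method of [Z, TZ1] uses transversality between different inverse branches, which a diffeomorphism does not have.

### New results

**Theorem A.** Let $A\in SL(2,\mathbb Z)$ have trace greater than $2$. Let $\tau\in C^\infty(\mathbb T^2,\mathbb R)$ not be of the form $c+w\circ A-w$ with $w$ smooth; for example, $\tau=\sin2\pi x_1$. Put
$$f_0(x,y)=(Ax,\;y+\tau(x)),\qquad (x,y)\in\mathbb T^2\times\mathbb T .$$

1. There are $C,\kappa>0$ and a $C^3$-neighbourhood of $f_0$ in $\mathrm{Diff}^\infty(\mathbb T^3)$ in which every $f$ is partially hyperbolic and has an SRB measure $\mu_f$. For $\nu=\mathrm{Leb}$ and for $\nu=\mu_f$,
$$\Big|\int\psi\cdot\varphi\circ f^n\,d\nu-\int\psi\,d\nu\int\varphi\,d\mu_f\Big|\le Ce^{-\kappa n}\|\varphi\|_{\rm Lip}\|\psi\|_{\rm Lip}.\tag{1}$$
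2. For every integer $r\ge1$, some path-connected $C^3$-open neighbourhood of $f_0$ has $C^r$ response, and $t\mapsto\chi^c(f_t)$ is $C^r$ along every smooth family in it.
3. Every $C^\infty$-neighbourhood of $f_0$ contains maps with $\chi^c>0$ and maps with $\chi^c<0$.

**Theorem B.** Let $\lambda\ge2$ be an integer, and let $\tau\in C^\infty(\mathbb T,\mathbb R)$ not be of the form $c+w(\lambda x)-w(x)$ with $w$ smooth. For every integer $r\ge 1$, the map $f_0(x,y)=(\lambda x,y+\tau(x))$ has a path-connected $C^\infty$-open neighbourhood, consisting of partially hyperbolic local diffeomorphisms, on which the following hold.

1. The Perron–Frobenius operator is bounded on $H^{r+2}(\mathbb T^2)\subset C^r$. It has $1$ as a simple eigenvalue, and the rest of its spectrum lies in a fixed disc of radius less than $1$. The normalized eigenfunction is the density of the SRB measure.
2. The response is $C^r$, and $\chi^c$ is $C^r$ along smooth families.
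3. $\chi^c$ takes both signs.

Theorem B contains the main theorem of [TZ1], with the smallest possible degree and one base map for all $r$. A spectral gap and $C^r$ response near this $f_0$ are due to Zhang [Z]; the assertions about $\chi^c$ are the new part. In Theorem A, estimate (1) takes the place of the spectral statement. We do not claim $r=\infty$ on an open set.

Smoothness comes from a general criterion.

**Theorem C.** Let $f_t$, with $t$ in a compact interval, be a smooth family of diffeomorphisms of a closed Riemannian manifold. Suppose there are invariant splittings $E^s\oplus E^c\oplus E^u$ with uniformly bounded projections, and $\chi_\pm>0$, such that for $n\ge0$
$$\|Df_t^n|E^s\|\le Ce^{-\chi_-n},\qquad \|Df_t^{\pm n}|E^c\|\le Ce^{\chi_\pm n},\qquad \|Df_t^{-n}|E^u\|\le Ce^{-\chi_+n}.$$
Let $\varphi$ be smooth, and suppose $|\int\varphi\circ f_t^n\,d\mathrm{vol}-\int\varphi\,d\mu_t|\le Ce^{-\kappa n}$ for all $t$ and $n$. Then $t\mapsto\int\varphi\,d\mu_t$ is $C^r$ for every integer
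$$r<\kappa\,(1/\chi_++1/\chi_-).$$

Section 2 proves Theorem C. Sections 3–6 prove Theorem A(1), Section 7 proves Theorem B(1), and Section 8 proves the remaining assertions.

## 2. Response from mixing

We integrate by parts in the space of orbits, as in Malliavin calculus. The vector field used is a weighted form of least-squares shadowing [WHB].

Let $F_t$ be a smooth family of smooth self-maps of a closed manifold $M$. Let $\psi(x)$ and $\varphi_t(x)$ be smooth, and put
$$a_n(t)=\int\psi\cdot\varphi_t\circ F_t^n\,d\mathrm{vol}.$$
Given $\chi_\pm>0$, let $\chi=(1/\chi_++1/\chi_-)^{-1}$ and $m=\lfloor n\chi/\chi_-\rfloor$. Define
$$w_k=e^{\chi_-(m-k)}\quad(0\le k\le m),\qquad w_k=e^{\chi_+(k-m)}\quad(m\le k\le n).$$
Then $1\le w_k\le\Lambda:=Ce^{\chi n}$. Consider the following condition.

**(S)** For all $t$ and $n\ge1$, every $F_t$-orbit $x_0,\dots,x_n$ with $x_0\in\operatorname{supp}\psi$, and all $b_k\in T_{x_k}M$ with $|b_k|\le w_k$, the equations $v_k-DF_t\,v_{k-1}=b_k$ $(1\le k\le n)$ have a solution with $|v_k|\le Cn^2w_k$.

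**Lemma 1.** Under (S), $\|a_n\|_{C^j}\le C_jn^{C_j}e^{j\chi n}$ for every $j$. If also $\|a_{n+1}-a_n\|_{C^0}\le Ce^{-\kappa n}$, then $a_n$ converges in $C^r$ for every integer $r<\kappa/\chi$.

*Proof.* Embed $M$ in $\mathbb R^D$, with tubular neighbourhood $N$ and nearest-point projection $\Pi$. Replace $F_t,\varphi_t$ by $F_t\circ\Pi,\varphi_t\circ\Pi$. Replace $\psi$ by a smooth density, compactly supported in $\Pi^{-1}(\operatorname{supp}\psi)$, which projects to $\psi\,d\mathrm{vol}$. This preserves $a_n$. It preserves (S) because $D\Pi$ kills normal vectors.

On the space of points $(t,\mathbf x)$ with $\mathbf x\in N^{n+1}$, define
$$\Theta(t,\mathbf x)=\big(x_k-F_t(x_{k-1})\big)_{k=1}^n .$$
Give domain and target the flat metrics $dt^2+\sum w_k^{-2}|dx_k|^2$ and $\sum w_k^{-2}|d\Theta_k|^2$. Say that a tensor field has *order $i$* if, for every $j\ge0$, its $j$-th derivative is bounded by $C_jn^{C_j}\Lambda^{i+j}$ at the points where $\Theta=0$ and $x_0\in\operatorname{supp}\psi$.

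On unit vectors, the $k$-th component of $D^j\Theta$ is $O(w_k^j)$, since neighbouring weights are comparable. Hence $\|D^j\Theta\|\le C_j\sqrt n\,\Lambda^{j-1}$, and $D\Theta$ has order $0$.

Let $B=D_{\mathbf x}\Theta$, which is surjective. By (S), $\|(BB^*)^{-1}\|\le Cn^5$ at the points in question. Differentiating the inverse shows that $(BB^*)^{-1}$ has order $0$. Therefore
$$V=-B^*(BB^*)^{-1}\partial_t\Theta$$
has order $0$, and $\operatorname{div}V=\operatorname{tr}D_{\mathbf x}V$ has order $1$. So the operator $\mathcal D\Psi=(\partial_t+V)\Psi+\Psi\operatorname{div}V$ raises the order by one.

Write $\langle\Psi\rangle(t)=\int\Psi(t,x_0,F_tx_0,\dots,F_t^nx_0)\,dx_0$. The change of variables $(t,\mathbf x)\mapsto(t,x_0,\Theta)$ has Jacobian $1$, and $(\partial_t+V)\Theta=0$. The divergence theorem in $x_0$ therefore gives $\frac d{dt}\langle\Psi\rangle=\langle\mathcal D\Psi\rangle$. Apply this $j$ times to $\Psi=\psi(x_0)\varphi_t(x_n)$, which has order $0$. This proves the first assertion.

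For $j>r$, interpolation between $C^0$ and $C^j$ gives
$$\|a_{n+1}-a_n\|_{C^r}\le C_jn^{C_j}\exp\big(-\kappa(1-r/j)n+r\chi n\big).$$
This is summable when $j$ is large. ∎

*Proof of Theorem C.* We check (S). Split each $b_k$ into its three components. Solve the stable equation with $v_0^s=0$, the unstable equation with $v_n^u=0$, and the central equation with $v_m^c=0$. Each component of $v_k$ is a sum of at most $n$ terms $\pm Df_t^{k-i}b_i^*$.

We have $w_i/w_k\le e^{\chi_-(k-i)}$ for $i\le k$, and $w_i/w_k\le e^{\chi_+(i-k)}$ for $i\ge k$. So the stable and unstable terms are $O(w_k)$. In a central term $i$ lies between $m$ and $k$, so it too is $O(w_k)$. Lemma 1 now applies. ∎

This verification uses a splitting only along the given orbit segment. It therefore also works for local diffeomorphisms.

## 3. Standard geometry near $f_0$

In Sections 3–6, $f$ is $C^3$-close to the map $f_0$ of Theorem A. The letter $\varepsilon$ denotes a positive number, which may change from line to line and tends to $0$ as the neighbourhood shrinks. *All other constants are independent of $f$ and remain valid when the neighbourhood shrinks.*

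Let $Ae_u=\lambda e_u$ and $Ae_s=\lambda^{-1}e_s$, with $\lambda>1$. On the universal cover write $x=ue_u+se_s$. Subscripts on $\tau$ denote derivatives.

We use the following consequences of normal hyperbolicity [HPS, BP].

- The map $f$ has a uniformly Hölder invariant splitting $E^s\oplus E^c\oplus E^u$, uniformly close to that of $f_0$. Measured by $ds$, $dy$, $du$, the three multipliers are within a factor $e^{\varepsilon}$ of $\lambda^{-1},1,\lambda$.
- The centre leaves are circles, and they are uniformly $C^2$ graphs over $y$.
- They are the fibres of a continuous map $\pi:\mathbb T^3\to\mathbb T^2$, which is $\varepsilon$-close to the projection and satisfies $\pi f=A\pi$. It maps strong stable and unstable leaves homeomorphically onto stable and unstable lines.

In the coordinates $(\pi,y)$, the map $f$ becomes $(x,y)\mapsto(Ax,g_x(y))$. The $g_x$ are uniformly $C^2$, and $|\log g_x'|\le\varepsilon$.

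If a chord $p'-p$ lies in the unstable cone $\{|\Delta s|\le|\Delta u|,\ |\Delta y|\le C|\Delta u|\}$, then it stays there and grows at rate $\lambda e^{\pm\varepsilon}$. Iterating until $\pi p'-\pi p$ could reach unit size gives $|p-p'|\le C|\pi p-\pi p'|^{1/2}$ at small distances. The same holds for the stable cone. For nearby points on one strong leaf, the same comparison gives
$$|p-p'|\ge c|\pi p-\pi p'|^{1+\varepsilon}.\tag{2}$$
A chord with $\Delta y=0$ lies in one of the two cones. So $x\mapsto g_x$ is $\frac12$-Hölder into $C^0$, and by interpolation $\frac14$-Hölder into $C^1$.

The stable holonomy between the circles over $x$ and $x'$ is $\lim_n(g^n_{x'})^{-1}g^n_x$. Unstable holonomies are given by the analogous limit. These limits converge exponentially in $C^1$, and the approximants have Hölder constants growing at most exponentially. The usual truncation argument gives $\theta\in(0,\frac14]$ with the following property.

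**(G1)** Consider compositions of at most eight maps, each being some $g_x$, a holonomy over distance at most $1$, or an inverse of one of these. Such compositions have derivative in $[e^{-\varepsilon},e^\varepsilon]$. They and their $y$-derivatives are uniformly $\theta$-Hölder in $y$ and in the base points. As $f\to f_0$ they converge uniformly to the corresponding rotations.

Let $R=\{x_R+ae_u+be_s:a\in U,\ b\in V\}$ be a small rectangle, where $U,V$ are intervals with left endpoint $0$. The *plaque* $W(b,y)$ is the strong unstable arc over $U\times\{b\}$ whose height at $a=0$ is $y$. Similarly, a strong stable arc over $\{a\}\times V$ has *label* $z$ if its height at $b=0$ is $z$. Let $H_{a,b}(y)$ be the label of the stable arc that meets $W(b,y)$ over $(a,b)$. Thus $H_{a,b}$ is a composition of two holonomies. We lift it to $\mathbb R$ continuously in $(a,b)$.

Let $J^u$ be the unstable multiplier. Each plaque $W$ carries the probability $\nu_W$ whose density with respect to $du$ is proportional to $\prod_{k\ge1}J^u(f^{-k}p_W)/J^u(f^{-k}p)$, where $p_W\in W$ is a reference point. The same truncation argument applies to this product. After decreasing $\theta$, independently of $R$, we have:

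**(G2)** For Lipschitz $\varphi$ and an interval $U'\subset U$, the integral $\int\varphi\,d\nu_W$ and the $\nu_W$-mass over $U'$ are uniformly $\theta$-Hölder functions of $(b,y)$. That mass tends uniformly to $|U'|/|U|$ as $f\to f_0$.

Finally, absolute continuity of the unstable foliation [BP] gives:

**(G3)** The conditional measures of Lebesgue measure on plaques have uniformly Hölder densities with respect to $\nu_W$.

Fix $\sigma=\theta/10$ and $\vartheta=\theta^2$.

## 4. Non-integrability at every scale

Call a continuous real function $\psi$ on an interval *$C_0$-regular* if, for all subintervals $J'\subset J$ and $t=|J'|/|J|$,
$$C_0^{-1}t^{1+\sigma}\operatorname{osc}_J\psi\le\operatorname{osc}_{J'}\psi\le C_0t^{1-\sigma}\operatorname{osc}_J\psi .$$
For fixed values of the other variables, put
$$Y(a)=H_{a,b'}^{-1}H_{a,b}(y),\qquad Z(b)=H_{a',b}H_{a,b}^{-1}(z).$$

**Proposition 2.** There are $\rho_1,C_0>0$ such that, for $f$ near $f_0$ and $R$ with sides at most $\rho_1$, all the functions $Y$ and $Z$ are $C_0$-regular. Moreover, with $c,C$ depending on $R$,
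$$c\,(|J||b-b'|)^{1+\sigma}\le\operatorname{osc}_JY\le C\,(|J||b-b'|)^{1-\sigma}.\tag{3}$$

The proof compares $Y$ with the slope of the stable bundle of $f_0$. This is the "template" idea of Tsujii [T1]. The stable bundle of $f_0$ is spanned by $e_s+T(x)\partial_y$, where $T$ is continuous and
$$T\circ A=\lambda(T+\tau_s).\tag{4}$$
Put $L(t)=1+|\log t|$.

**Lemma 3.** Let $m(w)=c_1T(x+we_u)+c_2w$, with $(c_1,c_2)\ne0$. For intervals $J'\subset J$ with $|J|\le1$ and $t=|J'|/|J|$,
$$\frac{t}{CL(t)}\le\frac{\operatorname{osc}_{J'}m}{\operatorname{osc}_Jm}\le CtL(t),\qquad \operatorname{osc}_Jm\ge\frac{|J|\,(|c_1|+|c_2|)}{CL(|J|)} .$$

*Proof.* For an unstable segment $J$ with $|J|\le1$, let $|J|N(J)$ be the uniform distance from $T|_J$ to the affine functions. We claim that $c\le N(J)\le C$. Iterating (4) gives
$$T(A^kx+we_u)=\lambda^kT(x+\lambda^{-k}we_u)+\sum_{j=1}^k\lambda^j\tau_s(A^{k-j}x+\lambda^{-j}we_u).$$
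The second $w$-derivative of the sum is bounded by a constant $K$. Taking $\lambda^k|J|\in[1,\lambda)$ gives $N(J)\le C$.

Suppose $N(J_i)\to0$. Choose $k_i$ with $\lambda^{k_i}|J_i|\to\infty$ and $\lambda^{k_i}|J_i|N(J_i)\to0$. On $A^{k_i}J_i$, the function $T$ is then within $o(1)$ of a function with second derivative bounded by $K$. These segments become dense, so for all $x$ and $h$,
$$|T(x+he_u)-2T(x)+T(x-he_u)|\le Kh^2.$$
Hence $\partial_u^2T\in L^\infty$, and so $\partial_uT\in L^2$. By (4), $\tau_{su}=(\partial_uT)\circ A-\partial_uT$. Thus the Fourier coefficients of $\tau_{su}$ sum to zero along each nonzero $A^{\mathsf T}$-orbit in $\mathbb Z^2$.

The factor $(k\cdot e_u)(k\cdot e_s)$ is nonzero and constant along such an orbit. So the coefficients of $\tau$ also sum to zero along it. Their partial sums along orbits then decay rapidly and define a smooth $w$ with $\tau=c+w\circ A-w$. This contradiction proves the claim.

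Let $k_J$ be the slope of a best affine approximation of $T|_J$. The claim gives
$$\operatorname{osc}_Jm\asymp|J|\,\big(|c_1|+|c_1k_J+c_2|\big).$$
It also gives $|k_J-k_{J'}|\le C$ when $t\ge\frac12$. Repeated halving yields $|k_J-k_{J'}|\le CL(t)$ in general, and $|k_J|\le CL(|J|)$. Both assertions follow. ∎

**Lemma 4.** Write two strong unstable leaves of $f$ in $\mathbb R^3$ as graphs over $u$, and let $v=(v_s,v_y)$ be their difference. Then, pointwise,
$$|v_s'|\le\varepsilon(|v|+|v_y'|),\qquad|v_y''|\le C(|v|+|v_y'|).$$

*Proof.* Let $(\alpha,\beta,\alpha_2,\beta_2)=(s',y',s'',y'')$ be the jet of the leaf through a point. These jets are uniformly bounded. The map $f_0$ acts on jets by
$$\alpha\mapsto\lambda^{-2}\alpha,\qquad\beta\mapsto\lambda^{-1}(\beta+\tau_u+\tau_s\alpha),\qquad\alpha_2\mapsto\lambda^{-3}\alpha_2,$$
$$\beta_2\mapsto\lambda^{-2}(\beta_2+\tau_{uu}+2\tau_{us}\alpha+\tau_{ss}\alpha^2+\tau_s\alpha_2).$$
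Since $f$ is $C^3$-close to $f_0$, its action is $C^1$-close to this one on bounded sets of jets.

Fix points $p,p'$. For each jet coordinate $\omega$, put
$$[\omega]=\sup_{k\ge0}\lambda^{-3k/2}\,|\omega(f^{-k}p)-\omega(f^{-k}p')|<\infty .$$
Let $d=|p-p'|$, and let $\Sigma$ be $d$ plus the four brackets. We have $|f^{-k}p-f^{-k}p'|\le C\lambda^{3k/2}d$. Read the equation for $\beta$ backwards in time and the other three forwards. This gives
$$[\alpha]+[\alpha_2]\le\lambda^{-1/2}([\alpha]+[\alpha_2])+\varepsilon\Sigma,$$
$$[\beta_2]\le\lambda^{-1/2}[\beta_2]+C(d+[\alpha]+[\alpha_2])+\varepsilon\Sigma,$$
$$[\beta]\le|\beta(p)-\beta(p')|+\lambda^{-1/2}[\beta]+C(d+[\alpha])+\varepsilon\Sigma .$$
Hence $[\alpha]\le\varepsilon\Sigma$ and $\Sigma\le C(d+|\beta(p)-\beta(p')|)$. Apply this to points of the two leaves with the same $u$. ∎

*Proof of Proposition 2.* Choose $t_0\in(0,1)$ with $CL(t_0)\le t_0^{-\sigma}/4$, where $C$ is the constant of Lemma 3. We will next choose a small $\rho$, and then $\rho_1<\rho$. Here $o(1)$ means a quantity that tends uniformly to $0$ as $\rho_1\to0$ and $f\to f_0$, with $\rho$ fixed.

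Assume $b\ne b'$. Let $J\subset U$ have left endpoint $a_0$, and choose $n\ge0$ with $\rho/\lambda<\lambda^n|J|\le\rho$. For $a\in J$ define three points:

- $p(a)$ is the point of $f^nW(b,y)$ over $A^n(a,b)$;
- $q(a)$ is the point of the stable leaf of $p(a)$ over $A^n(a,b')$;
- $p'(a)$ is the point of $f^nW(b',Y(a_0))$ over $A^n(a,b')$.

Then $q(a)\in f^nW(b',Y(a))$, and $q(a)$ and $p'(a)$ lie on one centre circle. Let $D(a)$ be the height of $q(a)$ minus the height of $p'(a)$.

These two heights are the images of $Y(a)$ and $Y(a_0)$ under a single map: an unstable holonomy, followed by $g^n_{(a_0,b')}$, followed by an unstable holonomy over distance at most $\rho$. At time $k\le n$ the two points concerned are the ends of a stable–unstable quadrilateral path whose stable sides project to length $\lambda^{-k}|b-b'|$. By (G1) they are within $C(\lambda^{-k}\rho_1)^\theta$ of each other. The distortion is therefore $1+o(1)$, and
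$$D(a)=c_n(1+o(1))\,\big(Y(a)-Y(a_0)\big),\tag{5}$$
where $c_n$ is independent of $a$ and $|\log c_n|\le\varepsilon n$.

Let $v$ be the graph of the leaf through $p'(a)$ minus that of the leaf through $p(a)$. Let $u=u(a)$ be the $u$-coordinate of $p(a)$. Go from $p(a)$ to $q(a)$ along the stable leaf, then to $p'(a)$ along the centre leaf, then along the unstable leaf back to the coordinate $u$. In the coordinates $(u,s,y)$ the total displacement is $(0,v_s(u),v_y(u))$.

The three arcs have length $o(1)$. Their directions are within $o(1)$ of the invariant directions of $f_0$ at $p(a)$. Comparing components gives
$$D(a)=T(x)\,v_s(u)-v_y(u)+o(|v(u)|),\tag{6}$$
where $x$ is the $\mathbb T^2$-coordinate of $p(a)$.

Put $u_0=u(a_0)$, $c_1=v_s(u_0)$, $c_2=-v_y'(u_0)$ and $M=|c_1|+|c_2|$. Since $D(a_0)=0$, the same comparison gives
$$|v(u_0)|\asymp|c_1|\asymp|p(a_0)-q(a_0)|.$$
By Lemma 4 and Gronwall's inequality, $|v|+|v_y'|\le CM$ for $|u-u_0|\le1$.

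Put $w=\lambda^n(a-a_0)$ and $x_0=A^n(a_0,b)$. Since $\pi$ is close to the projection, $u-u_0=w+o(1)$ and $x=x_0+we_u+o(1)$. Combining (5), (6) and Lemma 4,
$$c_nY(a)=\mathrm{const}+c_1T(x_0+we_u)+c_2w+O(\rho^2M)+o(M).$$

On any subinterval of relative length at least $t_0$, Lemma 3 shows that the main term oscillates by at least $ct_0\rho M/L(t_0\rho)$. Choose $\rho$, and then $\rho_1$ and the neighbourhood, so that the errors are less than $1/100$ of this. For $|J'|=t_0|J|$ we obtain
$$t_0^{1+\sigma}\le\operatorname{osc}_{J'}Y/\operatorname{osc}_JY\le t_0^{1-\sigma}.$$
Iterating along nested intervals shows that $Y$ is $t_0^{-2}$-regular. The map $f_0^{-1}$ also satisfies the hypotheses of Theorem A, and the same argument for $f^{-1}$ shows that $Z$ is regular.

For $J=U$, the integer $n$ is bounded in terms of $R$. So (2) gives $\operatorname{osc}_UY\ge c|c_1|\ge c|b-b'|^{1+\sigma}$.

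For the upper bound take $z=H_{a,b}(y)$. Then $Z(b)=H_{a',b'}(Y(a'))$ and $Z(b')=H_{a',b'}(Y(a))$. Regularity of $Z$ gives $\operatorname{osc}_UY\le C|b-b'|^{1-\sigma}$. Regularity of $Y$ now gives (3). ∎

## 5. Averaging along plaques is smoothing

The next lemma is a martingale version of Dolgopyat's induction on scales [D1]; compare also [DJ]. We write $\operatorname{avg}$ for a Lebesgue average.

**Lemma 5.** Let $\Phi:[0,1]^2\to\mathbb R$ be continuous. Suppose that every difference $\Phi(\cdot,b)-\Phi(\cdot,b')$ and every difference $\Phi(a,\cdot)-\Phi(a',\cdot)$ is uniformly within $\zeta$ of a $C_0$-regular function. Put
$$\Omega(J,I)=\sup_{a,a'\in J,\ b,b'\in I}|\Phi(a,b)-\Phi(a',b)-\Phi(a,b')+\Phi(a',b')|$$
and $\Omega=\Omega([0,1],[0,1])$. Then the operator on $L^2[0,1]$ with kernel $e^{i\Phi}$ has norm at most $C(\Omega^{-c}+\zeta)$, where $C,c>0$ depend only on $C_0$.

*Proof.* The norm is at most $1$, so we may assume that $\zeta$ is small and $\Omega$ is large. Let $E_k$ be averaging over dyadic intervals of length $2^{-k}$, and let $q=2^{-1/2}$. For such an interval $J$, put
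$$[G]_J^2=\sum_{j\ge0}q^j\operatorname{avg}_J|E_{k+j}G-E_kG|^2 .$$

*Step 1.* If $\psi$ is $C_0$-regular and $0<c_1\le\operatorname{osc}_J\psi\le2$, then
$$|\operatorname{avg}_JG|\le C\big([G]_J+[e^{i\psi}G]_J\big),\tag{7}$$
with $C$ depending on $C_0$ and $c_1$.

To see this, rescale so that $J=[0,1]$. The functions $m=e^{i\psi}$ are bounded in $C^{1/2}$, and their uniform closure contains no constant. By compactness, $[m]\ge c$. Let $G_0=G-E_0G$ and $d_i=E_{i+1}-E_i$. Then
$$E_j(mG_0)=E_jm\cdot E_jG_0+\sum_{i\ge j}E_j(d_im\cdot d_iG_0),\qquad\|d_im\|_\infty\le Cq^i .$$
By Cauchy–Schwarz, $\|E_j(mG_0)\|_2\le\|E_jG_0\|_2+C[G]$. Hence $[mG_0]\le C[G]$. Now $|E_0G|\,[m]\le[mG]+[mG_0]$ gives (7).

*Step 2.* By regularity, every $J$ of length $2^{-k}$ satisfies $\Omega(J,[0,1])\ge C_0^{-1}4^{-k}(\Omega-2\zeta)-2\zeta$. This exceeds $1$ for $k\le N:=\lfloor\frac12\log_2\Omega-C\rfloor$.

Fix such a dyadic $J$. Partition $[0,1]$ into the maximal dyadic intervals $I$ with $\Omega(J,I)\le1$. Regularity, applied to the parent of $I$, gives $a,a'\in J$ for which $\Phi(a,\cdot)-\Phi(a',\cdot)$ has oscillation between $c$ and $1$ on $I$. On subintervals of a sufficiently small fixed relative length $t_1$, this function oscillates by at most $c/4$.

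Consequently each $b\in I$ has an interval $I_b\subset I$ of length $t_1|I|$ such that
$$c/4\le\operatorname{osc}_J\big(\Phi(\cdot,b')-\Phi(\cdot,b)\big)\le1\qquad(b'\in I_b).$$

*Step 3.* Let $\|h\|_2=1$, $G_b(a)=e^{i\Phi(a,b)}h(a)$ and $e_k=\int\|E_kG_b\|_2^2\,db$. The sequence $e_k$ is nondecreasing and at most $1$. We must bound $e_0$. For $b'\in I_b$, (7) gives
$$|\operatorname{avg}_JG_b|^2\le C\big([G_b]_J^2+[G_{b'}]_J^2+\zeta^2\operatorname{avg}_J|h|^2\big).$$
Average over $b'\in I_b$, bounding that average by $t_1^{-1}$ times the average over $I$. Then integrate over $b\in I$, sum over $I$, and average over $J$. By orthogonality of martingale differences,
$$e_k\le C\sum_{j\ge0}q^j(e_{k+j}-e_k)+C\zeta^2\qquad(k\le N).$$

Put $S_k=(1-q)\sum_jq^je_{k+j}\le1$. The last inequality gives $e_k\le pS_k+\zeta^2$ for some $p<1$. Since $S_k=(1-q)e_k+qS_{k+1}$,
$$S_k\le p'S_{k+1}+C\zeta^2,\qquad p'=\frac q{1-(1-q)p}<1 .$$
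Thus $e_0\le S_0\le(p')^N+C\zeta^2$. ∎

Fix a rectangle $R$ as in Proposition 2. On $V\times\mathbb T$, let $\|\cdot\|_{\mathcal C}$ be the supremum norm plus the Lipschitz constant for the metric
$$d=|b-b'|^\vartheta+|y-y'|^\theta .$$
Let $k_0$ be a smooth probability density supported in $[-1,1]$. For $j\ge1$ let $k_j(y)=2^jk_0(2^jy)-2^{j-1}k_0(2^{j-1}y)$. Let $\Delta_j$ be convolution with $k_j$ in $y$, so that $\sum_j\Delta_jh=h$ in $L^2$.

**Proposition 6.** There is $\gamma>0$ with the following property. Suppose
$$|K(a,b,z)|\le K^*(a,z),\qquad|K(a,b,z)-K(a,b',z)|\le|b-b'|^\vartheta K^*(a,z).$$
Put $\mathcal AK(b,y)=\operatorname{avg}_{a\in U}K(a,b,H_{a,b}y)$. Then
$$\|\Delta_j\mathcal AK\|_2\le C2^{-\gamma j}\|K^*\|_2,\qquad\|\Delta_j\mathcal AK\|_{\mathcal C}\le C4^j\|K^*\|_2 .$$

*Proof.* We have
$$\Delta_j\mathcal AK(b,y)=\operatorname{avg}_a\int k_j(y-H_{a,b}^{-1}z)\,K(a,b,z)\,(H_{a,b}^{-1})'(z)\,dz .$$
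The second bound follows from this formula, (G1), and $\|k_j\|_{C^1}\le C4^j$. For the first bound we may assume that $j$ is large. Define $\delta$ and $\ell$ by
$$\eta:=2^j=\delta^{-2-4\sigma},\qquad\ell=\delta^{2-3\sigma}.$$

*Localization.* Divide $R$ into congruent rectangles $J\times I$ with sides in $[\delta,2\delta]$. Fix one of them, with lower left corner $(a_0,b_0)$. Replacing $K(a,b,\cdot)$ by $K(a,b_0,\cdot)$ on each rectangle costs $C\delta^\vartheta\|K^*\|_2$ in total. Put
$$K_a=K(a,b_0,H_{a,b_0}(\cdot)),\qquad\Gamma_{a,b}=H_{a,b_0}^{-1}H_{a,b}.$$
By Jensen's inequality, it suffices to prove
$$\operatorname{avg}_{b\in I}\big\|\operatorname{avg}_{a\in J}\Delta_j(K_a\circ\Gamma_{a,b})\big\|_{L^2(\mathbb T)}^2\le C\delta^c\operatorname{avg}_{a\in J}\|K_a\|_2^2 .\tag{8}$$

By (G1), $\Gamma_{a,b}'=1+O(\delta^\theta)$. Let $y_0$ range over a grid in $\mathbb T$ with spacing in $[\ell/4,\ell/2]$. Put
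$$y_b=\Gamma_{a_0,b}^{-1}(y_0),\qquad\Phi(a,b)=\Gamma_{a,b}(y_b)-y_0 .$$
For each $b$, the intervals $[y_b-\ell,y_b+\ell]$ cover $\mathbb T$.

*The phase.* The function $\Phi$ vanishes when $a=a_0$ or $b=b_0$, and $\Phi(\cdot,b)+y_0$ is one of the functions $Y$. So (3) gives
$$|\Phi|\le C\delta^{2-2\sigma}\ll\ell,\qquad\Omega(J,I)\ge c\delta^{2+2\sigma}.$$
Since $\ell\delta^\theta=\delta^{2+7\sigma}$, for $|t|\le3\ell$ we have
$$\Gamma_{a,b}(y_b+t)=y_0+t+\Phi(a,b)+O(\delta^{2+7\sigma}).\tag{9}$$
It follows that
$$\Gamma_{a,b'}^{-1}\Gamma_{a,b}(y_b)=y_{b'}+\Phi(a,b)-\Phi(a,b')+O(\delta^{2+7\sigma}),$$
$$\Gamma_{a',b}\Gamma_{a,b}^{-1}(y_0)=y_0+\Phi(a',b)-\Phi(a,b)+O(\delta^{2+7\sigma}).$$
The first left side is a function $Y$ of $a$. The second is $H_{a',b_0}^{-1}\circ Z$ for a function $Z$ of $b$. Both are regular with a uniform constant.

We may therefore apply Lemma 5 to $\xi\Phi$, rescaled to the unit square. If $\delta^\sigma\le|\xi|/\eta\le\delta^{-\sigma}$, then $\Omega\ge c\delta^{-\sigma}$ and $\zeta\le C\delta^{2\sigma}$. For these $\xi$, the averaging operator with kernel $e^{i\xi\Phi}$ has norm at most $C\delta^c$.

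*Conclusion.* Let $\tilde K_a(t)=K_a(y_0+t)\mathbf 1_{|t|\le2\ell}$. Change variables in the convolution and use (9). For $|t|\le\ell$ this gives
$$\Delta_j(K_a\circ\Gamma_{a,b})(y_b+t)=(k_j*\tilde K_a)(t+\Phi)+O\Big(\delta^{3\sigma}\,\eta\int_{|t'-t-\Phi|\le3/\eta}|\tilde K_a(t')|\,dt'\Big).$$
By Young's inequality, the error has $L^2(dt)$ norm at most $C\delta^{3\sigma}\|\tilde K_a\|_2$.

After averaging over $a$, the main term has Fourier transform in $t$ equal to
$$\hat k_j(\xi)\operatorname{avg}_{a\in J}e^{i\xi\Phi(a,b)}\,\mathcal F\tilde K_a(\xi).$$
In the range of $\xi$ above, use the operator bound. Outside it, use $|\hat k_j(\xi)|\le C\min(|\xi|/\eta,\eta/|\xi|)\le C\delta^\sigma$. By Plancherel's theorem, the contribution of $y_0$ to (8) is at most $C\delta^c\operatorname{avg}_a\|\tilde K_a\|_2^2$. The intervals $[y_0-2\ell,y_0+2\ell]$ have bounded overlap, so summing over $y_0$ proves (8). ∎

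## 6. Uniform exponential mixing

Fix a Markov partition for $A$ by rectangles $U\times V$ with sides at most $\rho_1$. Let $X=\bigsqcup V\times\mathbb T$ be the space of plaques, with the normalized measure $|U|\,db\,dy$. The norm $\|\cdot\|_{\mathcal C}$ on $X$ is the maximum over the components.

By the Markov property, $U$ is a union of intervals $U_i$, and $f$ maps the part of $W$ over $U_i$ onto a plaque $\phi_i(W)$. Here
$$\phi_i(b,y)=(\lambda^{-1}b+c_i,\;G_{i,b}(y)),$$
with $G_{i,b}$ as in (G1). Let $p_i(W)$ be the $\nu_W$-mass over $U_i$, and let $p_i^0=|U_i|/|U|$. Then $f_*\nu_W=\sum_ip_i(W)\nu_{\phi_i(W)}$. By (G2), $|\log(p_i/p_i^0)|\le\varepsilon$. Define the Markov operator
$$Ph=\sum_ip_i\cdot h\circ\phi_i .$$

Let $\|h\|_{\mathcal B}$ be the infimum of the numbers $M$ for which $h=\sum_{j\ge0}h_j$ with
$$\|h_j\|_2\le M2^{-\gamma j},\qquad\|h_j\|_{\mathcal C}\le M4^j .$$
Bounded sets for this norm are precompact in $L^2$, and $\|h\|_{\mathcal B}\le\|h\|_{\mathcal C}$.

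**Lemma 7.** For $n\ge0$,
$$\|P^nh\|_{\mathcal C}\le C(n+1)e^{\varepsilon n}\|h\|_{\mathcal C},\qquad\|P^nh\|_2\le Ce^{\varepsilon n}\|h\|_2,\tag{10}$$
$$\|P^nh\|_{\mathcal B}\le Ce^{\varepsilon n}\big(\|h\|_2+\lambda^{-\vartheta n}\|h\|_{\mathcal C}\big).\tag{11}$$

*Proof.* Apply the same $k$ branches to two plaques over one rectangle. By (G1), their heights then differ by at most $e^{\varepsilon k}(|y-y'|+C|b-b'|^\theta)$. So their $d$-distance grows by a factor at most $Ce^{\varepsilon k}$. The $p_i$ are $d$-Lipschitz, and telescoping their products gives the first bound.

Consider the point over $(a,b)$ with stable label $z$. For $a$ outside a countable set, its itinerary $i_0,i_1,\dots$ depends only on $a$. Let $W_k(a,b,z)$ be the plaque containing its $k$-th image. Then $P^nh=\mathcal AK$, where
$$K=h(W_n)\prod_{k<n}p_{i_k}(W_k)/p^0_{i_k}.$$
The product is at most $e^{\varepsilon n}$. The $n$-th iterate of the skew product preserves $dx$ and distorts $dy$ by at most $e^{\varepsilon n}$. Hence
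$$\|h(W_n)\|_{L^2(da\,db\,dz)}\le Ce^{\varepsilon n}\|h\|_2,$$
which gives the second bound.

Points on one stable arc remain on a common stable arc. So (G1) gives
$$d\big(W_k(a,b,z),W_k(a,b',z)\big)\le C(\lambda^{-k}|b-b'|)^\vartheta .$$
The logarithm of the product is therefore $\vartheta$-Hölder in $b$, uniformly in $n$. Proposition 6 applies with
$$K^*(a,z)=Ce^{\varepsilon n}\Big(\inf_b|h(W_n(a,b,z))|+\lambda^{-\vartheta n}\|h\|_{\mathcal C}\Big),$$
and gives (11). ∎

**Proposition 8.** There are $C,\kappa>0$ such that $\operatorname{osc}_XP^nh\le Ce^{-\kappa n}\|h\|_{\mathcal C}$ for all $f$ near $f_0$.

*Proof.* Let $|h|_*$ be the $L^2$ distance from $h$ to the constants.

*The unperturbed map.* For $f_0$ all holonomies are rotations. By (3), stable–unstable loops produce a nontrivial interval of rotations, so $f_0$ is accessible. A $C^2$ volume-preserving, centre-bunched, accessible partially hyperbolic diffeomorphism is mixing [BW]. Hence the operator $P_0$ of $f_0$ satisfies $P_0^nh\to\int h$ weakly in $L^2$.

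By (11) with $\varepsilon=0$, this sequence is precompact in $L^2$ when $h\in\mathcal C$. So $|P_0^nh|_*\to0$. By compactness, the convergence is uniform on bounded sets of $\mathcal C$.

*A renewal inequality.* Let $D(n)=\sup\{|P^nh|_*:\|h\|_{\mathcal B}<1\}$. Take such an $h$, with a decomposition $h=\sum h_j$ for $M=1$. Choose an integer $L$ with $4\lambda^{-\vartheta L}\le2^{-\gamma}$. By (11),
$$\|P^{Lj}h_j\|_{\mathcal B}\le C_1e^{\varepsilon Lj}2^{-\gamma j}.$$
Choose $j_0\ge1$ with $C_1\sum_{j\ge j_0}2^{-\gamma j/2}\le\frac14$. The remaining part $h_{<}=\sum_{j<j_0}h_j$ satisfies $\|h_<\|_{\mathcal C}\le4^{j_0}$.

Given $\delta>0$, choose $n_1$ so that $|P_0^{n_1}h_<|_*\le\delta$ on this ball. For $f$ close to $f_0$, (G1) and (G2) give $|P^{n_1}h_<|_*\le2\delta$. Subtract the mean and apply (11) for $n_2$ further steps. Take $\delta$ small, then $n_2$ large, then $\varepsilon$ small. With $n_*=n_1+n_2$ we obtain
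$$\|P^{n_*}h_<-\mathrm{const}\|_{\mathcal B}\le\tfrac14 .$$
Use (10) for the terms with $Lj>n$. For $n\ge n_*$ this gives
$$D(n)\le\tfrac14D(n-n_*)+\sum_{j_0\le j\le n/L}C_1e^{\varepsilon Lj}2^{-\gamma j}D(n-Lj)+Ce^{\varepsilon n}2^{-\gamma n/L}.$$

Choose $\kappa_1>0$ with $e^{\kappa_1n_*}\le2$ and $e^{2\kappa_1L}\le2^{\gamma/2}$, and require $\varepsilon\le\kappa_1$. Then
$$e^{\kappa_1n}D(n)\le\tfrac34\max_{k<n}e^{\kappa_1k}D(k)+C .$$
Hence $D(n)\le Ce^{-\kappa_1n}$.

Finally, Hölder functions satisfy $\operatorname{osc}h\le C|h|_*^c\,\|h\|_{\mathcal C}^{1-c}$ for some $c>0$. Combine this with (10), and shrink the neighbourhood so that $\varepsilon<c\kappa_1/2$. ∎

*Proof of Theorem A(1).* Let $\mathfrak m$ be a stationary probability of $P$ on the compact space $X$. Then $\mu_f=\int\nu_W\,d\mathfrak m(W)$ is $f$-invariant. Apply Proposition 8 to $h(W)=\int\varphi\,d\nu_W$. It shows that $\int\varphi\circ f^n\,d\nu_W$ converges to $\int\varphi\,d\mu_f$ exponentially, uniformly in $W$ and $f$.

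Let $\psi$ be Hölder along $W$. Cut $W$ according to itineraries of length $\lfloor n/2\rfloor$. On each piece, $\psi$ is constant up to an exponentially small error. Also, $f^{\lfloor n/2\rfloor}$ maps the normalized measure on the piece to some $\nu_{W'}$. So (1) holds for $\nu=\nu_W$ and such $\psi$, with a smaller $\kappa$. Integrating over $W$ gives (1) for $\mu_f$, and by (G3) for Lebesgue measure.

Suppose $\int\varphi\,d\mu_f=0$. Since $f^k_*\nu_W$ is a convex combination of plaque measures,
$$\int\varphi\circ f^k\cdot\varphi\circ f^{k+n}\,d\nu_W=O(e^{-\kappa n})$$
uniformly in $k$. The Birkhoff sum of length $N$ thus has second moment $O(N)$. Chebyshev's inequality and Borel–Cantelli along the squares show that the Birkhoff averages tend to $0$ $\nu_W$-almost everywhere. Using a countable dense family of observables and (G3), we conclude that $\mu_f$ is the SRB measure. ∎

## 7. The spectral gap for endomorphisms

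We prove Theorem B(1). This is essentially contained in [Z, T2]; we include a short proof using the symbol from [T2]. Now $f_0(x,y)=(\lambda x,y+\tau(x))$.

Along a uniformly random backward orbit $(x_{-k})$ of $x$, put $\beta_n=\sum_{k=1}^n\lambda^{-k}\tau'(x_{-k})$. We first show that $\beta_\infty$ has no atoms.

The function $p(x,c)=\mathbb P(\beta_\infty=c)$ is upper semicontinuous and vanishes for large $|c|$. It equals the average of $p(x',\lambda c-\tau'(x'))$ over the preimages $x'$ of $x$. Suppose it has a positive maximum at $(x,c)$. Then the maximum is attained at all the successive pairs so obtained, and these pairs stay bounded. This forces $\beta_\infty=c$ for every backward orbit of $x$.

So the maximum is $1$. It is attained over a dense set of $x$, hence over every $x$. Thus $\beta_\infty=c(x)$ is a smooth function satisfying $\lambda c(\lambda x)=c(x)+\tau'(x)$. It has mean zero, and integrating this equation contradicts the hypothesis on $\tau$.

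Fix an integer $s\ge2$. The Perron–Frobenius operator $\mathcal P_f$ on $H^s$ is dual to $\mathcal K_fv=v\circ f$ on $H^{-s}$. The operator $\mathcal P_f^n(1-\Delta)^{-s}\mathcal K_f^n$ is pseudodifferential, with principal symbol
$$\sum_{f^n(p)=q}|\det Df^n(p)|^{-1}\,|Df^n(p)^{\mathsf T}\xi|^{-2s}.$$
For $f_0$ this is $\mathbb E\big[(\lambda^{2n}(\xi_1+\beta_n\xi_2)^2+\xi_2^2)^{-s}\big]$. The integrand is uniformly bounded on $|\xi|=1$. By the absence of atoms and compactness, the expectation tends to $0$ uniformly.

For a fixed large $n$, Gårding's inequality therefore gives
$$\|\mathcal K_f^nv\|_{-s}\le\tfrac12\|v\|_{-s}+C\|v\|_{-s-1},\tag{12}$$
uniformly for $f$ in a $C^\infty$-neighbourhood of $f_0$. By Hennion's theorem, the essential spectral radius is less than $1$.

The operator $\mathcal P_{f_0}$ is the adjoint of an $L^2$-isometry. So any eigenvalue $z$ with $|z|\ge1$ is semisimple and has modulus $1$, and its eigenfunctions satisfy $v\circ f_0=z^{-1}v$. Each Fourier component $v_k(x)e^{2\pi iky}$ satisfies the same equation. If one with $k\ne0$ were nonzero, its powers would give infinitely many independent eigenfunctions with unimodular eigenvalues. This is impossible. Hence $v$ depends only on $x$, and it is constant because $x\mapsto\lambda x$ is mixing.

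As $f\to f_0$, we have $\mathcal K_f\to\mathcal K_{f_0}$ in the norm of operators $H^{-s}\to H^{-s-1}$. By the Keller–Liverani theorem [KL], this convergence and the uniform inequality (12) imply that the simple eigenvalue and the gap persist uniformly. Thus, for some $\varrho<1$,
$$\Big\|\mathcal P_f^nv-\rho_f\int v\Big\|_{H^s}\le C\varrho^n\|v\|_{H^s},\qquad\rho_f=\lim\mathcal P_f^n1\ge0 .$$
For smooth $\varphi$ with $\int\varphi\rho_f=0$,
$$\int\varphi\circ f^k\cdot\varphi\circ f^{k+n}=\int\varphi\,\mathcal P_f^n(\varphi\,\mathcal P_f^k1)=O(\varrho^n).$$
As in Section 6, $\rho_f\,\mathrm{Leb}$ is the SRB measure.

Taking $s=r+2$ proves Theorem B(1). Taking $s=2$ gives (1) for $\psi=1$ and $\nu=\mathrm{Leb}$, on a neighbourhood and with a rate independent of $r$.

## 8. Smoothness and the sign of the central exponent

We treat both theorems together. For endomorphisms, $e_u=\partial_x$, $u=x$, and there is no stable direction. An unstable line along a forward orbit is then obtained by iterating the horizontal line. We write $\chi^u$ for the unstable exponent of $\mu_f$.

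### Proof of A(2) and B(2)

For $k=1,2$, lift $f$ to the bundle of $k$-planes by $\hat f(p,E)=(f(p),Df(p)E)$. Let $E_0=\mathbb Re_u$ if $k=1$, and $E_0=\operatorname{span}(e_u,\partial_y)$ if $k=2$. Let $\hat\psi$ be a smooth probability density that depends only on $E$ and is supported near $E_0$. By domination, orbits starting in its support stay in a fixed compact cone, and the $E$-direction is contracted by $C\lambda^{-n/2}$ in $n$ steps.

For a smooth family $f_t$ and a smooth observable $\varphi_t(p,E)$, put
$$a_n(t)=\int\hat\psi\cdot\varphi_t\circ\hat f_t^n.$$

Condition (S) holds with $\chi_\pm=\varepsilon$. Indeed, the linear equation is triangular. Solve its base part as in Theorem C, and then solve its contracting fibre part forwards from $0$.

For $l\le n$ we have
$$\varphi_t\circ\hat f_t^n(p,E)=\varphi_t\circ\hat f_t^l(f_t^{n-l}p,E_0)+O(\lambda^{-l/2}).$$
The function $p\mapsto\varphi_t\circ\hat f_t^l(p,E_0)$ has Lipschitz norm $O(C^l)$. Take $l=\lfloor cn\rfloor$ with $c$ small, and apply (1). This gives $\|a_{n+1}-a_n\|_{C^0}=O(e^{-\kappa'n})$, with $\kappa'>0$ independent of the family and of $\varepsilon$.

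Shrink the neighbourhood until $r\varepsilon<\kappa'$. We can take it convex in the affine coordinates of the torus, hence path-connected. By Lemma 1, $a_n$ converges in $C^r$. Its limit is $\int\varphi_t\,d\hat\mu_{f_t}$, where $\hat\mu_f=\lim\hat f^n_*\hat\psi$ is an invariant probability projecting to $\mu_f$.

Observables independent of $E$ give $C^r$ response. The observable $\log|\det(Df_t(p)|_E)|$ gives $\chi^u(f_t)$ when $k=1$, and $\chi^u(f_t)+\chi^c(f_t)$ when $k=2$. So $\chi^c(f_t)$ is $C^r$. ∎

### Proof of A(3) and B(3)

Let $q(y)=\sin2\pi Ny$ and $R_c(x,y)=(x,y+c)$. Define
$$h_t^+(x,y)=(x+tq(y)e_u,\,y),\qquad h_t^-(x,y)=(x,\,y+tq(y)),\qquad f^\pm_{c,t}=R_c\circ f_0\circ h_t^\pm .$$
The shear $h^+$ is of the type used by Shub and Wilkinson [SW]. Take $N$ large, $c\in[0,1/N]$, and $|t|$ small in terms of $N$. These maps then lie in any prescribed $C^\infty$-neighbourhood of $f_0$.

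Use the lift with $k=1$, and let $\beta=dy/du$ be the slope of a line. Write $\hat\mu_{c,t}$ for the limit measure.

The map $f^-_{c,t}$ preserves the vertical direction, which is therefore its centre. The map $f^+_{c,t}$ preserves the plane field $\operatorname{span}(e_u,\partial_y)$ with Jacobian $\lambda$, so $\chi^u+\chi^c=\log\lambda$. It multiplies $du$ on a line by $\lambda(1+tq'(y)\beta)$. Therefore
$$\chi^c(f^\pm_{c,t})=\mp\int\log(1+tg)\,d\hat\mu_{c,t},\tag{13}$$
where $g=q'(y)\beta$ for the sign $+$, and $g=q'(y)$ for the sign $-$. We cut $\beta$ off smoothly outside the cone.

At $t=0$ the maps commute with vertical rotations. So the measures $(\hat f_{c,0}^{\,j})_*\hat\psi$ and $\hat\mu_{c,0}$ are rotation invariant and independent of $c$. In particular $\int g\,d\hat\mu_{c,0}=0$.

We also have $\int g^2\,d\hat\mu_{c,0}>0$. This is clear for the sign $-$. For the sign $+$, failure would mean that $\beta=0$ almost everywhere. The measure $\hat\mu_{c,0}$ projects to Lebesgue measure, and on its support $\beta\circ\hat f_{c,0}=\lambda^{-1}(\beta+\tau_u)$. We would get $\tau_u\equiv0$, so $\tau$ would be constant.

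Let $\mathcal L(c)=\partial_t|_{t=0}\int g\,d\hat\mu_{c,t}$, and let $\mathcal X=\partial_t\hat h^\pm_t|_{t=0}$. The $C^1$ convergence proved above is uniform in $c$. Hence, uniformly in $c$,
$$\mathcal L(c)=\lim_{n\to\infty}\sum_{j=1}^n\int\mathcal X\big(g\circ\hat R_{jc}\circ\hat f_0^{\,j}\big)\;d\big((\hat f_0^{\,n-j})_*\hat\psi\big).$$
For each $j\ge1$, the function $g\circ\hat R_{jc}$ has average zero over $c\in[0,1/N]$. So $\mathcal L$ has average zero, and $\mathcal L(c)\le0$ for some $c$. For this $c$,
$$\int\log(1+tg)\,d\hat\mu_{c,t}=t^2\Big(\mathcal L(c)-\frac12\int g^2\,d\hat\mu_{c,0}\Big)+o(t^2),$$
which is negative for small $t\ne0$. By (13), the family $f^+$ contains maps with $\chi^c>0$, and the family $f^-$ contains maps with $\chi^c<0$. This completes the proofs of Theorems A and B. ∎
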